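\documentclass[oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,mathtools,amssymb,amsthm,thmtools,enumitem}
\usepackage{hyperref}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\Fr}{Fr}

\title{A sharp homology gap for hypersurfaces of small curvature in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}
We consider closed hypersurfaces of any dimension that are immersed in the Euclidean unit ball. If all principal curvatures are less than $1+4/\sqrt3$ in absolute value, we prove that the hypersurface has the integral homology of a sphere, of a product of two spheres, or of a twisted sphere bundle over the circle. The constant is optimal in every dimension. This solves Gromov's minimal curvature problem for connected sums of two or more copies of $\Sp^1\times\Sp^{n-1}$ and for the tubes around the four Veronese planes. The proof cuts the hypersurface into almost convex domains immersed in a round sphere, and shows that each of them is contractible or a homotopy sphere. We also obtain a sharp bound for embedded minimal hypersurfaces of spheres, attained by Cartan's isoparametric examples.

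\tableofcontents

\section{Introduction}
A closed submanifold that is confined to a ball has to bend, and one expects complicated topology to require more bending. The minimal curvature problem of \textsc{Gromov} \cite{Gromov22,Gromov25} asks for the exact amount. In this article, we determine in every dimension the least curvature at which a hypersurface can have more homology than a product of two spheres.

Let $\Sigma$ be a closed connected smooth manifold of dimension $n\ge2$. For an immersion $X\colon\Sigma\to\R^{n+1}$ with principal curvatures $\kappa_1,\dots,\kappa_n$, we write
\begin{equation*}
  \curv(X)\coloneqq\max_{\Sigma}\max_i|\kappa_i|.
\end{equation*}
Neither embeddedness nor orientability is assumed. The problem is to compute
\begin{equation*}
  \mathcal C(\Sigma)\coloneqq\inf\bigl\{\curv(X)\mid X\colon\Sigma\to\R^{n+1}\text{ is an immersion with }|X|\le1\bigr\}.
\end{equation*}

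In high codimension, several sharp results are available. \textsc{Petrunin} \cite{PetruninTori} showed that tori constructed by Gromov have the least possible normal curvature. In \cite{PetruninVeronese}, he proved that a closed submanifold of the unit ball with normal curvatures less than $2/\sqrt3$ is homeomorphic to a sphere, the borderline cases being the Veronese embeddings of the four projective planes. \textsc{Chodosh--Li} \cite{ChodoshLi} computed the optimal value for $\Sp^n\times\Sp^1$ and proved a differentiable sphere theorem.

Much less is known in codimension one. By \textsc{Gromov} \cite[Section~10]{Gromov25}, the bound $\curv(X)\le2$ forces $\Sigma$ to be a sphere. Tubes around round spheres give $\mathcal C(\Sp^k\times\Sp^{n-k})\le3$. For tori, scalar curvature methods yield lower bounds that grow with $n$, see \cite{Gromov22,Gromov25}. To our knowledge, no restriction on the homology of a general hypersurface was known for any curvature bound beyond $3$. Our main result gives such a restriction with the best constant.

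\begin{theorem}\label{thm:main}
Let $X\colon\Sigma\to\R^{n+1}$ be an immersion with
\begin{equation*}
  |X|\le1,\qquad \curv(X)<1+\frac4{\sqrt3}.
\end{equation*}
Then $\Sigma$ has the integral homology of $\Sp^n$, of $\Sp^k\times\Sp^{n-k}$ for some $1\le k\le n-1$, or of the nonorientable $\Sp^{n-1}$-bundle over $\Sp^1$. If $n\ge3$, then $\pi_1(\Sigma)$ is trivial or infinite cyclic.
\end{theorem}

In particular, the sum of the Betti numbers is at most four over every field. For $n=3$, the Poincar\'e conjecture leaves only $\Sp^3$ and the two $\Sp^2$-bundles over $\Sp^1$. Matching constructions give the exact value of $\mathcal C$ for infinitely many manifolds in each dimension.

\begin{corollary}\label{cor:values}
We have $\mathcal C(\Sigma)=1+4/\sqrt3$ in the following cases.
\begin{enumerate}
  \item $\Sigma$ is the connected sum of $g\ge2$ copies of $\Sp^1\times\Sp^{n-1}$.
  \item $\Sigma$ is the unit normal bundle in $\R^{n+1}$ of the Veronese embedding of $\R P^2$, $\mathbb CP^2$, $\mathbb HP^2$ or $\mathbb OP^2$, where $n\ge4$, $7$, $13$ or $25$, respectively. Here the infimum is attained.
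\end{enumerate}
\end{corollary}

The proof passes through a statement about domains in the unit sphere. An \emph{almost convex domain} is a compact connected $n$-manifold $D$, $n\ge2$, with an immersion $F\colon D\to\Sp^n$ such that all principal curvatures of $\partial D$ are greater than
\begin{equation*}
  -\cot\frac\pi3=-\frac1{\sqrt3}.
\end{equation*}
The sign is chosen so that small balls have positive curvature, and $\partial D$ may be empty.

\begin{theorem}\label{thm:domain}
An almost convex domain is contractible or homotopy equivalent to a sphere.
\end{theorem}

This constant is optimal as well, as the complement of three disjoint balls of radius slightly less than $\pi/3$ shows. It has the same origin as the constant in \cite{PetruninVeronese}: three points of a unit sphere cannot have pairwise distances greater than $2\pi/3$. We turn this fact into a relation between the cohomology classes $1\times x-x\times1$, in the spirit of the zero-divisor estimates of \textsc{Farber} \cite{Farber}. The main difficulty is that $F$ need not be injective, so that points with nearby images may be far apart in $D$. We show that any three points contain a pair that is close in a suitable intrinsic sense, unless the universal cover of $D$ is contractible.

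To deduce \Cref{thm:main}, we project radially onto $\Sp^n$, as in \cite[Section~10]{Gromov25}. The projection of the hypersurface itself has uncontrolled singularities. We therefore first move each point along its normal line by a carefully chosen amount. The resulting map has only folds, and these cut $\Sigma$ into almost convex domains.

\Cref{thm:domain} also applies to hypersurfaces of $\Sp^{n+1}$. There, principal curvatures less than $1$ in absolute value characterize spheres, and Clifford products are the borderline case, see \cite[Section~10]{Gromov25} and \textsc{Chow--Wan} \cite{ChowWan}. For minimal hypersurfaces, and more generally for mean convex ones, we find the next threshold.

\begin{corollary}\label{cor:minimal}
Let $\Sigma\subset\Sp^{n+1}$ be a closed connected embedded hypersurface whose mean curvature does not change sign. If $|\kappa_i|<\sqrt3$ everywhere, then $\Sigma$ has the integral homology of $\Sp^n$ or of a product of two spheres.
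\end{corollary}

The minimal isoparametric hypersurfaces of \textsc{Cartan} \cite{Cartan} have principal curvatures $0,\pm\sqrt3$, and their $\Z_2$-Betti numbers add up to six. Hence $\sqrt3$ cannot be increased.

Our results leave the value of $\mathcal C$ open for most manifolds. For example, \Cref{thm:main} and a construction in \cite{Gromov22} only give $1+4/\sqrt3\le\mathcal C(\mathbb T^3)\le1+2\sqrt2$. For $n\ge4$, we do not determine the diffeomorphism types that occur in \Cref{thm:main}. We also do not know whether \Cref{cor:minimal} has an analogue for arbitrary immersions.

In \Cref{sec:domains}, we prove \Cref{thm:domain}. The decomposition of a hypersurface into almost convex domains is constructed in \Cref{sec:folds}. We combine the two in \Cref{sec:topology} to obtain \Cref{thm:main}, and we prove \Cref{cor:minimal}. \Cref{sec:examples} contains the extremal examples.

\section{Almost convex domains}\label{sec:domains}
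In this section, $D$ is an almost convex domain and $M$ is a connected covering space of $D$. The induced immersion $M\to\Sp^n$ is again called $F$. We write $\Fr$ for the topological boundary of a subset.

We use Alexander--Spanier cohomology with coefficients in a field, see \cite[Chapter~6]{Spanier}. A class is \emph{supported in} an open set $U$ if it is represented by a cocycle whose support is a closed set contained in $U$. A class that vanishes on a closed set is supported in its complement.

\subsection{Close points}
The outer parallel map of $\partial D$ at distance $s$ stretches the principal directions by $\cos s+\kappa_i\sin s$. Thus, almost convexity means that the outer normal exponential map is an immersion on $\partial D\times[0,\pi/3]$. It is then an immersion on $\partial D\times[0,\alpha]$ for some $\alpha\in(\pi/3,\pi/2)$. Attaching this collar, we extend $F$ to an immersion of
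\begin{equation*}
  \hat M\coloneqq M\cup\bigl(\partial M\times[0,\alpha)\bigr),
\end{equation*}
which we equip with the induced metric. Let $R\colon\hat M\to M$ be the retraction along the collar, and let $\delta$ be the distance to $M$. Geodesics can be continued as long as $\delta$ stays away from $\alpha$. In particular, through each $p\in M$ there is an inverse branch of $F$ over the open ball of radius $\alpha$ about $F(p)$.

We denote the spherical distance of $F(p)$ and $F(q)$ by $|pq|$. Fix $\tau\in(2\pi/3,2\alpha)$ and note that
\begin{equation}\label{eq:tau}
  \pi-\tau<\frac\tau2<\alpha.
\end{equation}

\begin{definition}
Two points of $M$ are \emph{close}, or \emph{$\tau$-close}, if they are joined by a geodesic of $\hat M$ of length at most $\tau$. The set of close pairs is $\Delta\subset M\times M$, and $N(q)$ is the set of points close to $q$.
\end{definition}

\begin{lemma}\label{lem:close}
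The following hold.
\begin{enumerate}
  \item The set $\Delta$ is closed in $M\times M$ and open in $\{(p,q)\mid |pq|\le\tau\}$. The two projections $\Delta\to M$ are homotopic.
  \item The set $N(q)$ is compact and contractible, and $|qp|=\tau$ for $p\in\Fr N(q)$. From each point of $N(q)\setminus\{q\}$ there is a path in $N(q)$ along which $|q\,\cdot|$ decreases strictly to $0$.
  \item Let $K\subset\Sp^n$ be a closed ball of radius $r\le\tau/2$. Two points of $F^{-1}(K)\subset M$ are close if and only if they lie in the same component of $F^{-1}(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\in\hat M$ and $r<2\alpha-\delta(m)$, let $N_r(m)$ be the set of points of $M$ that are joined to $m$ by a geodesic of length at most $r$. Along such a geodesic, we have
\begin{equation*}
  \delta\le\frac{r+\delta(m)}2<\alpha.
\end{equation*}
The geodesic is the lift of the unique shortest arc in $\Sp^n$, so it persists under limits and under small perturbations of its end points. Hence $N_r(m)$ is compact and open in $\{p\in M\mid|mp|\le r\}$, and the first claim in (1) follows in the same way. Composing the geodesics with $R$ gives the homotopy.

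Let $p\in N_r(m)$ with $p\ne R(m)$. If $p\in\partial M$, the geodesic from $p$ to $m$ does not start along the outer normal, since otherwise it would be a collar line and $p=R(m)$. So there is a vector at $p$ along which $|m\,\cdot|$ decreases and which points into $M$ if $p\in\partial M$. Therefore, $R(m)$ is the only local minimum of $|m\,\cdot|$ on $N_r(m)$, and $N_r(m)$ is connected. For $m=q\in M$, a partition of unity gives a vector field whose flow pushes $N(q)$ into arbitrarily small neighbourhoods of $q$. This proves (2).

Since $K$ has diameter at most $\tau$, points in one component of $F^{-1}(K)$ are close by (1). Conversely, let $p,q\in F^{-1}(K)$ be close. The inverse branches of $F$ through $p$ and $q$ agree at the midpoint of the connecting geodesic. Thus, they agree on the intersection of their domains, which is convex and contains the centre of $K$. This gives a lift $m$ of the centre with $\delta(m)\le r$ and $p,q\in N_r(m)$. As $N_r(m)$ is a connected subset of $F^{-1}(K)$, we obtain (3).
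\end{proof}

The next lemma explains the role of triples.

\begin{lemma}\label{lem:triple}
Suppose that among any three points of $M$ two are close. Then the reduced cohomology of $M$ has total dimension at most one over every field.
\end{lemma}

\begin{proof}
Either $M=N(q)$, or $M=N(p)\cup N(q)$ for a pair that is not close. So $M$ is compact. Let $x,z$ be homogeneous classes of positive degree, and indicate by an index the pull-back to $M^3$ under the corresponding projection. By \Cref{lem:close}(1), the class $x_i-x_j$ vanishes on the closed set of triples whose $i$-th and $j$-th points are close. These three sets cover $M^3$, so
\begin{equation*}
  (x_1-x_2)(x_2-x_3)(z_1-z_3)=0.
\end{equation*}
The K\"unneth component with positive degree in all three factors reads
\begin{equation*}
  x\otimes x\otimes z=\pm\,z\otimes x\otimes x.
\end{equation*}
Hence $x$ and $z$ are linearly dependent.
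\end{proof}

\subsection{Exits}
In this subsection, $M$ is the universal cover of $D$. We call the components of $M\setminus N(q)$ the \emph{exits} of $q$.

\begin{lemma}\label{lem:exits}
Let $e,e'$ be exits of $q$.
\begin{enumerate}
  \item The set $\Fr e$ is connected. A point of $\Fr e$ and a point of $\Fr e'$ are close if and only if $e=e'$.
  \item Close points of $M\setminus N(q)$ lie in the same exit.
  \item On the set of triples $(q,u,v)$ with $u,v\notin N(q)$, the condition that $u$ and $v$ lie in the same exit of $q$ is open and closed.
\end{enumerate}
\end{lemma}

\begin{proof}
The closed connected sets $\bar e$ and $M\setminus e$ cover $M$. Since $H^1(M)=0$, their intersection $\Fr e$ is connected. Its image lies in the closed ball of radius $\pi-\tau$ about $-F(q)$. By \eqref{eq:tau} and \Cref{lem:close}(3), its points are pairwise close.

Suppose that $u\in\Fr e$ and $v\in\Fr e'$ are close. As $|uv|<\tau$, nearby points $u'\in e$ and $v'\in e'$ are close too. They satisfy $|qu'|,|qv'|>\tau$ by \Cref{lem:close}(1). So they lie over a closed ball about $-F(q)$ of radius less than $\pi-\tau$, whose preimage misses $N(q)$. \Cref{lem:close}(3) shows that $e=e'$. This proves (1).

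By \Cref{lem:close}(3), two close points lie in a connected set of pairwise close points. If such a set met two exits, it would meet both of their frontiers, contradicting (1). This proves (2).

The condition in (3) is open because exits are path connected and $\Delta$ is closed. Now let $u\in e$ and $v\in e'\ne e$. Let $B$ be the open ball of radius $\tau/2$ about $-F(q)$, and let $C$ be the component of $F^{-1}(B)$ that contains $\Fr e$. The points of $\bar C$ are pairwise close, so by (1) the set $\bar C$ meets no exit other than $e$. Thus, $W\coloneqq e\cup C$ is open, contains $e$, misses $e'$, and
\begin{equation*}
  \Fr W\subset\{p\in N(q)\mid |qp|=\pi-\tau/2\}.
\end{equation*}
Since $\pi-\tau/2<\tau$, this compact set lies in $N(q')$ for all $q'$ near $q$. Hence $N(q')$ separates points near $u$ from points near $v$.
\end{proof}

\begin{proposition}\label{prop:oneexit}
If $M$ is not contractible, then every point has exactly one exit, and among any three points of $M$ two are close.
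\end{proposition}

\begin{proof}
\textbf{Step 1: A distinguished exit.}
As $M$ is simply connected and not contractible, there is a field over which $H^k(M)\ne0$ for some $k\ge1$. Take the least such $k$ for this field. Since $N(q)$ is contractible, $H^k(M)\cong H^k(M,N(q))$. A closed set disjoint from $N(q)$ meets only finitely many exits. Hence every class in $H^k(M)$ is uniquely a finite sum of classes supported in distinct exits of $q$.

The support of each summand lies in a closed connected subset of its exit. Indeed, remove from $M$ a small neighbourhood of $N(q)$ with compact smooth frontier, and join the finitely many remaining components in that exit by paths. For $q'$ near $q$, these connected sets miss $N(q')$, and they lie in distinct exits of $q'$ by \Cref{lem:exits}(3). So the summands are locally constant in $q$, and thus independent of $q$.

Consequently, there is a class $x\ne0$ which for every $q$ is supported in a single exit $e(q)$. By \Cref{lem:exits}(3), the set
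\begin{equation*}
  G_x\coloneqq\{(q,u)\mid u\in e(q)\}
\end{equation*}
is open and closed in $G\coloneqq(M\times M)\setminus\Delta$.

\textbf{Step 2: Symmetry.}
We claim that
\begin{equation}\label{eq:symmetry}
  q\in e(u)\quad\Longrightarrow\quad u\in e(q).
\end{equation}
The class $1\times x-x\times1$ vanishes on $\Delta$. So it is a sum $\zeta+\zeta'$ of classes supported in $G_x$ and in $G\setminus G_x$. By the uniqueness in Step 1, the restriction of $\zeta$ to $\{q\}\times M$ is $x$. The K\"unneth formula and the minimality of $k$ give $\zeta=1\times x+y\times1$ for some $y$. As $\zeta$ vanishes on the diagonal, $y=-x$. Restricting $\zeta$ to $M\times\{u\}$, we find that $x$ is supported in $\{q\mid(q,u)\in G_x\}$. This set is a union of exits of $u$, so it contains $e(u)$, which proves \eqref{eq:symmetry}.

\textbf{Step 3: There is no other exit.}
Suppose that $q$ has an exit $e'\ne e(q)$, and let $p\in e'$. By \Cref{lem:exits}(2), the connected set $e(q)$ misses $N(p)$, so it lies in an exit of $p$. This exit supports $x$, whence $e(q)\subset e(p)$. By \eqref{eq:symmetry}, the point $q$ lies in an exit of $p$ other than $e(p)$, and the same argument gives $e(p)\subset e(q)$. Thus $e(p)=e(q)$ for all $p\in e'$. A fixed point $u\in\Fr e(q)$ then satisfies $|up|=\tau$ for all $p$ in the open set $e'$. This is impossible, since $F$ is an immersion between manifolds of the same dimension.

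\textbf{Step 4: Triples.}
Choose $\tau'\in(2\pi/3,\tau)$. Steps 1--3 apply to $\tau'$ as well. Suppose that two points are $\tau$-close but not $\tau'$-close to a point $q$. The paths from \Cref{lem:close}(2) join them to the connected frontier of the unique $\tau'$-exit of $q$. These paths and the frontier lie over the closed ball of radius $\pi-\tau'$ about $-F(q)$. Hence the two points are $\tau'$-close.

Now assume that three points are pairwise not $\tau$-close. Move one of them along a path until it first becomes $\tau$-close to another one. Then move the remaining point, if necessary, until it first becomes $\tau$-close to one of these two. No pair has become $\tau'$-close, since $\tau'$-close pairs lie in the interior of $\Delta$. But one of the points is $\tau$-close to both others, which contradicts the previous paragraph.
\end{proof}

\subsection{The homotopy type}

\begin{proof}[Proof of \Cref{thm:domain}]
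Let $M$ be the universal cover. First, assume that $M$ is not contractible. Coverings map close pairs to close pairs. So by \Cref{prop:oneexit}, we can apply \Cref{lem:triple} to $M$ and to every intermediate cover. In particular, $M$ is compact, and its reduced integral homology is $\Z$ in a single degree. Being simply connected, $M$ is homotopy equivalent to a sphere. If the finite group $\pi_1(D)$ were nontrivial, some cover would have fundamental group $\Z_p$ for a prime $p$. Its first and second $\Z_p$-Betti numbers would both be nonzero, contradicting \Cref{lem:triple}. Hence $D=M$.

Second, assume that $M$ is contractible and $D$ is not. Then $\pi_1(D)$ is infinite and torsion free. With its length metric, $M$ is a noncompact proper geodesic space with a cocompact group of isometries. So it contains a minimizing line, and any two distinct ends are joined by one.

Let $\sigma\colon\R\to M$ be such a line. Points at intrinsic distance at most $\tau$ are close by \Cref{lem:close}(1). By cocompactness,
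\begin{equation*}
  \lambda\coloneqq\sup\{s'-s\mid\sigma(s)\text{ and }\sigma(s')\text{ are close}\}<\infty.
\end{equation*}
For $q=\sigma(s)$, let $s_-$ and $s_+$ be the first and the last time at which $\sigma$ lies in $N(q)$. Choose $s$ with $s_+-s>\lambda-\tau$. As $s-s_-\ge\tau$, the points $\sigma(s_-)$ and $\sigma(s_+)$ are not close. By \Cref{lem:exits}(1), the two tails of $\sigma$ lie in different exits of $q$. By \Cref{lem:exits}(3), they eventually lie in different exits of every point of $M$.

Thus $M$ has at least two ends, and distinct ends lie in distinct unbounded exits of one fixed point. There are only finitely many unbounded exits. By \textsc{Hopf} \cite{Hopf}, a finitely generated group has $0$, $1$, $2$ or infinitely many ends, and it is virtually cyclic if it has two. As $\pi_1(D)$ is torsion free, we conclude that $\pi_1(D)\cong\Z$. So $D$ is homotopy equivalent to $\Sp^1$.
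\end{proof}

The following consequence will rule out torsion when two domains are glued.

\begin{lemma}\label{lem:cup}
Let $(D_1,F_1)$ and $(D_2,F_2)$ be almost convex domains with a common boundary $\Gamma$ on which $F_1=F_2$. If $x\in H^*(D_1)$ and $y\in H^*(D_2)$ have positive degrees, then $x|_\Gamma\smile y|_\Gamma=0$.
\end{lemma}

\begin{proof}
We may assume that $D_1$ is not contractible. Choose $\tau$ admissible for both domains, and fix $q\in D_1$. Let $K_1$ be the closed ball of radius $\tau$ about $F_1(q)$, and let $K_2$ be the closed ball of radius $\pi-\tau$ about $-F_1(q)$. They cover $\Sp^n$, so it suffices to show that $x$ vanishes on $F_1^{-1}(K_1)$ and $y$ vanishes on $F_2^{-1}(K_2)$.

By \Cref{lem:close}, the set $F_2^{-1}(K_2)$ has finitely many components, and each lies in a contractible set $N(p)$. This settles the claim for $y$.

The set $F_1^{-1}(K_1)$ is the disjoint union of $N(q)$ and a compact subset of $D_1\setminus N(q)$. If $D_1$ is simply connected, then $D_1\setminus N(q)\subset N(p)$ for any $p\notin N(q)$, by \Cref{prop:oneexit}. Otherwise $D_1\simeq\Sp^1$, and we saw above that $N(\tilde q)$ separates the two ends of the universal cover, for any lift $\tilde q$ of $q$. Then every loop in $D_1\setminus N(q)$ is contractible in $D_1$. In both cases $x$ vanishes on $D_1\setminus N(q)$, and it vanishes on $N(q)$.
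\end{proof}

\section{Fold decomposition}\label{sec:folds}
Our aim in this section is the following statement.

\begin{proposition}\label{prop:folds}
Under the assumptions of \Cref{thm:main}, there are a continuous map $\phi\colon\Sigma\to\Sp^n$ and a closed two-sided hypersurface $\Gamma\subset\Sigma$, possibly empty or disconnected, with the following property. Each piece obtained by cutting $\Sigma$ along $\Gamma$, with the map $\phi$ and the smooth structure induced by $\phi$, is an almost convex domain.
\end{proposition}

\subsection{Parallel hypersurfaces}
Set
\begin{equation*}
  c\coloneqq\frac2{\sqrt3},\qquad\rho\coloneqq2c=\frac4{\sqrt3}.
\end{equation*}
After scaling, we have $\curv(X)<1$ and $|X|<1+\rho$. Let $S$ be the double cover of $\Sigma$ formed by the unit normals. It carries a unit normal field $\nu$ and an involution $\iota$ with $\nu\circ\iota=-\nu$. Let $A=d\nu$ be the shape operator, so $\|A\|<1$. We split the position vector as $X=v+u\nu$ with $v$ tangential, and define
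\begin{equation*}
  X_t\coloneqq X+t\nu,\qquad Y\coloneqq X_{-1},\qquad Z\coloneqq X_1.
\end{equation*}
Since $dX_t=dX\circ(I+tA)$, we have
\begin{equation}\label{eq:gradient}
  \nabla|X_t|^2=2(I+tA)v.
\end{equation}
So for $|t|\le1$, all these functions have the same critical points, namely the zeros of $v$. There, $|Y|=|u-1|$ and $|Z|=|u+1|$, and the Hessian of $\frac12|X|^2$ is $I-uA$. After a small translation, $|X|^2$ is a Morse function. After a small dilation, $c$ is a regular value of $|Y|$ and $|Z|$.

The map $(q,t)\mapsto X_t(q)$ is an immersion of $S\times[-1,1]$. The pull-back of the radial vector field of $\R^{n+1}$ is
\begin{equation*}
  \xi=\bigl((I+tA)^{-1}v,\;u+t\bigr).
\end{equation*}
Where $X_t\ne0$, the map $\Phi(q,t)\coloneqq X_t(q)/|X_t(q)|$ is a submersion to $\Sp^n$ whose fibres are tangent to $\xi$. Regarding $|Y|$ and $|Z|$ as functions on $S\times[-1,1]$, we obtain from \eqref{eq:gradient} that
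\begin{equation}\label{eq:monotone}
  \xi|Y|^2>0\quad\text{and}\quad\xi|Z|^2>0\qquad\text{wherever }v\ne0.
\end{equation}

\begin{lemma}\label{lem:signs}
There is a regular value $a\in(0,\rho-2)$ of $|Y|$ and $|Z|$ such that $\{|Y|\ge a,\ |Z|\ge a\}$ is a disjoint union of closed sets $S^+$ and $S^-=\iota(S^+)$ with
\begin{equation*}
  |Y|<\rho\ \text{ on }S^+,\qquad|Z|<\rho\ \text{ on }S^-.
\end{equation*}
\end{lemma}

\begin{proof}
Choose $\rho_0\in(2,\rho)$ with $|X|\le1+\rho_0$, and let
\begin{equation*}
  U\coloneqq\{|Y|>\rho_0-2,\ |Z|>\rho_0-2\}.
\end{equation*}
By \eqref{eq:gradient}, both $|Y|$ and $|Z|$ are nondecreasing along the flow of $v$. Critical points with $|u|\le1$ are strict local minima of $|X|$. Hence the orbit of any other point of $U$ converges to a critical point in $U$ with $|u|>1$.

If $u>1$ at the limit, then there
\begin{equation*}
  |Y|=u-1\le\rho_0,\qquad|Z|=|Y|+2>\rho_0.
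\end{equation*}
So the orbit stays in $\{|Y|\le\rho_0\}$ and enters $\{|Z|>\rho_0\}$. If $u<-1$, the same holds with $Y$ and $Z$ exchanged. These alternatives exclude each other. They define two disjoint open sets, exchanged by $\iota$, which cover $U$ up to finitely many points. As $n\ge2$, each component of $U$ meets only one of them. The claim follows for any regular value $a\in(\rho_0-2,\rho-2)$.
\end{proof}

\subsection{A cross-section of the radial field}
Consider the function
\begin{equation*}
  h(r)\coloneqq\sqrt{r^2-cr+c^2}=\sqrt{1+(r-c/2)^2}.
\end{equation*}
It is the third side of a triangle in which sides of lengths $r$ and $c$ enclose the angle $\pi/3$. We have $|h'|<1$ and $1\le h<2$ on $[0,\rho)$. This is the point where the value of $\rho$ enters. Define
\begin{equation*}
  g_\pm(q,t)\coloneqq t\pm\bigl(h(|X_t(q)|)-1\bigr).
\end{equation*}

\begin{lemma}\label{lem:graphs}
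Over $\{|Y|<\rho\}$, the zero set of $g_+$ is the graph of a smooth function $t_+$ with values in $(-1,0]$. Over $\{|Z|<\rho\}$, the zero set of $g_-$ is the graph of $t_-=-t_+\circ\iota$. On these graphs we have $X_t\ne0$, $\partial_tg_\pm>0$ and, respectively,
\begin{equation}\label{eq:xig}
  \xi g_+=\frac{|Z|^2-c^2}{2h(|X_t|)},\qquad\xi g_-=\frac{c^2-|Y|^2}{2h(|X_t|)}.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat $g_+$. It is strictly increasing in $t$, because $|h'|<1$. Moreover, $g_+(q,-1)=h(|Y|)-2<0$ and $g_+(q,0)\ge0$. So there is a unique zero. If $X_t=0$ at this zero, then $v=0$ and $|Z|=1-t=h(0)=c$, although $c$ is a regular value. Hence $X_t\neq 0$, and $t_+$ is smooth.

On the graph, write $r=|X_t|$ and $h=h(r)=1-t$. Then $Z=X_t+h\nu$, so
\begin{equation*}
  |Z|^2=r^2+2h(u+t)+h^2.
\end{equation*}
Using $\xi t=u+t$, $\xi r=r$ and $2hh'=2r-c$, we compute
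\begin{equation*}
  2h\,\xi g_+=2h(u+t)+2r^2-cr=|Z|^2+r^2-cr-h^2=|Z|^2-c^2.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of \Cref{prop:folds}]
\textbf{Step 1: The cross-section.}
Since $|Z-Y|=2$ and $a+2<\rho$, both $t_+$ and $t_-$ are defined on the disjoint sets $\{|Y|\le a\}$ and $\{|Z|\le a\}$. We take
\begin{itemize}
  \item the graph of $t_+$ over $S^+\cup\{|Z|\le a\}$,
  \item the graph of $t_-$ over $S^-\cup\{|Y|\le a\}$.
\end{itemize}
The two base sets cover $S$. They meet along the hypersurfaces
\begin{equation*}
  W^+\coloneqq S^+\cap\{|Y|=a\},\qquad W^-\coloneqq S^-\cap\{|Z|=a\}.
\end{equation*}
On $W^\pm$, we have $|X|\ge1-a>c/2$, and therefore $t_+<0<t_-$. We join the two graphs by the walls $\{(q,t)\mid q\in W^\pm,\ t_+(q)\le t\le t_-(q)\}$. The result is a piecewise smooth hypersurface $S'\subset S\times(-1,1)$ on which $X_t\ne0$. It is invariant under $(q,t)\mapsto(\iota q,-t)$, and its quotient is homeomorphic to $\Sigma$.

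On $W^+$, we have $|Y|=a<c<2-a\le|Z|$. By \eqref{eq:xig}, the field $\xi$ crosses both graphs there from below to above. The region above $S'$ touches the wall over $W^+$ from the side $|Y|>a$. By \eqref{eq:monotone}, the field $\xi$ crosses this wall from below to above as well. So we can round the corners over $W^+$ while keeping $S'$ transverse to $\xi$. We do the same over $W^-$ by symmetry.

By \eqref{eq:xig}, the field $\xi$ is now tangent to $S'$ exactly over
\begin{equation*}
  \Gamma^+\coloneqq S^+\cap\{|Z|=c\}\quad\text{and}\quad\Gamma^-\coloneqq\iota(\Gamma^+).
\end{equation*}
These are disjoint closed two-sided hypersurfaces in the interiors of $S^+$ and $S^-$. Away from them, $\Phi|_{S'}$ is a local diffeomorphism. This map descends to $\phi\colon\Sigma\to\Sp^n$, and we let $\Gamma$ be the image of $\Gamma^+$.

\textbf{Step 2: The fold.}
At a point of $S'$ over $\Gamma^+$, \eqref{eq:xig} and \eqref{eq:monotone} give
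\begin{equation*}
  \xi g_+=0,\qquad\xi\xi g_+=\frac{\xi|Z|^2}{2h}>0.
\end{equation*}
By the Morse lemma with parameters, there are local coordinates $(\omega,y)$ on $S\times(-1,1)$ with $\omega=\Phi$ and
\begin{equation*}
  g_+=y^2+m(\omega).
\end{equation*}
At the point in question, $dm(\partial_t\Phi)=\partial_tg_+>0$. Hence $\phi$ maps each of the two sides of $\Gamma$ locally homeomorphically onto $\{m\le0\}$. So every piece becomes a smooth manifold with boundary that is immersed by $\phi$. The vector $\partial_t\Phi$ points out of it.

\textbf{Step 3: The curvature of the boundary.}
Consider the wall
\begin{equation*}
  V\coloneqq\{(q,t)\mid q\in\Gamma^+,\ t_+(q)\le t\le1\}.
\end{equation*}
Since $v\ne0$ on $\Gamma^+$, we have $X_t\ne0$ on $V$. By \eqref{eq:monotone}, the field $\xi$ is transverse to $V$, so $\Phi|_V$ is an immersion.

For fixed $q\in\Gamma^+$, the curve $t\mapsto\Phi(q,t)$ runs along the great circle in the plane spanned by $Z(q)$ and $\nu(q)$. Both vectors are orthogonal to $dZ(T_q\Gamma^+)$, because $|Z|$ is constant on $\Gamma^+$. So at $t=1$, these arcs meet the hypersurface $Z(\Gamma^+)/c$ orthogonally. The triangle with vertices $0$, $Z$ and $X_{t_+}$ has sides $c$, $r=|X_{t_+}|$ and $1-t_+=h(r)$. Hence every arc has length $\pi/3$.

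It follows that $\phi(\Gamma)$ is parallel to $Z(\Gamma^+)/c$. Up to reparametrization, $\Phi|_V$ is the outer normal exponential map of the adjacent pieces on $\Gamma\times[0,\pi/3]$. As this map is an immersion, the pieces are almost convex.
\end{proof}

\section{Topology of the hypersurface}\label{sec:topology}

\subsection{Gluing the pieces}

\begin{lemma}\label{lem:types}
An almost convex domain $D$ with nonempty boundary is of one of the following types.
\begin{enumerate}[label=\textup{(\Roman*)}]
  \item $D$ is contractible, and $\partial D$ is an integral homology sphere.
  \item $D\simeq\Sp^{n-1}$, and $\partial D$ consists of two integral homology spheres. The inclusion of each into $D$ is a homology isomorphism.
  \item $D\simeq\Sp^k$ with $1\le k\le n-2$. The boundary is connected, $H_1(\partial D;\Z)\to H_1(D;\Z)$ is onto, and $\partial D$ is not an integral homology sphere.
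\end{enumerate}
\end{lemma}

\begin{proof}
Being immersed in $\Sp^n$, the manifold $D$ is orientable and stably parallelizable. All assertions but the last follow from \Cref{thm:domain}, the duality $H_j(D,\partial D;\Z)\cong H^{n-j}(D;\Z)$ and the exact sequence of the pair. Suppose that $\partial D$ is a homology sphere in case (III). Then $H_k(D;\Z)\cong H_k(D,\partial D;\Z)$. So $n=2k$, and the intersection form of $D$ modulo $2$ is nondegenerate of rank one. But this form is alternating, because the Wu classes of $D$ vanish. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
We apply \Cref{prop:folds}. If $\Gamma$ is empty, then $\phi$ is a covering and $\Sigma$ is a sphere. Otherwise, \Cref{lem:types} shows that pieces of type (III) can only be glued to pieces of type (III), and that every piece has at most two boundary components. Since $\Sigma$ is connected, three cases remain.

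\textbf{Case 1: A chain with ends of type (I) and inner pieces of type (II).}
By the Mayer--Vietoris sequence, $\Sigma$ is an integral homology sphere. For $n\ge3$, all pieces are simply connected, and so is $\Sigma$ by van Kampen's theorem.

\textbf{Case 2: A cycle of pieces of type (II).}
Cutting $\Sigma$ along one component of $\Gamma$ gives a homology cobordism between two homology spheres. Hence $\Sigma$ has the integral homology of one of the two $\Sp^{n-1}$-bundles over $\Sp^1$. For $n\ge3$, van Kampen's theorem gives $\pi_1(\Sigma)\cong\Z$.

\textbf{Case 3: Two pieces $D_1\simeq\Sp^k$ and $D_2\simeq\Sp^j$ of type (III).}
Fix a field and generators $x\in H^k(D_1)$ and $y\in H^j(D_2)$. The space $H^*(\Sigma,D_1)\cong H^*(D_2,\Gamma)$ has one generator in each of the degrees $n-j$ and $n$. In the exact sequence of $(\Sigma,D_1)$, the connecting homomorphism $\partial^*$ can therefore be nonzero only on $x$, and only if $k+1=n-j$. In that case, \Cref{lem:cup} gives
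\begin{equation*}
  \langle\partial^*x\smile y,[D_2,\Gamma]\rangle=\pm\langle x|_\Gamma\smile y|_\Gamma,[\Gamma]\rangle=0,
\end{equation*}
so $\partial^*x=0$ by duality. Thus, over every field, $H^*(\Sigma)$ has a basis in the degrees $0$, $k$, $n-j$ and $n$. It follows that the integral homology is free, and Poincar\'e duality yields $j=k$. This is the homology of $\Sp^k\times\Sp^{n-k}$.

If $k\ge2$, then $\Sigma$ is simply connected. If $k=1$, then $\pi_1(\Gamma)$ maps onto $\pi_1(D_i)\cong\Z$ for $i=1,2$. So $\pi_1(\Sigma)$ is cyclic and equals $H_1(\Sigma;\Z)\cong\Z$.
\end{proof}

\subsection{Hypersurfaces of the sphere}

\begin{proof}[Proof of \Cref{cor:minimal}]
Let $\Omega\subset\Sp^{n+1}$ be a closed domain bounded by $\Sigma$ whose boundary has nonnegative mean curvature. The focal distance of $\Sigma$ is greater than $\pi/6$ on both sides.

We recall the rolling argument of \textsc{Howard} \cite{Howard}. Suppose that the normal injectivity radius of $\Sigma$ in $\Omega$ is less than the focal distance. Then two sheets of the parallel hypersurface at that radius touch without crossing, and their inner normals point towards each other. The sum of their mean curvatures at the contact point is therefore nonpositive. But inner parallel hypersurfaces have positive mean curvature, since $\Sp^{n+1}$ has positive Ricci curvature. This is a contradiction.

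Hence, for some $r>\pi/6$, the set $D\coloneqq\{p\in\Omega\mid\operatorname{dist}(p,\Sigma)\ge r\}$ is a smooth domain diffeomorphic to $\Omega$. Its outer normal exponential map is an immersion on $\partial D\times[0,r+\pi/6]$, so $D$ is almost convex. By \Cref{thm:domain}, $\Omega$ is contractible or homotopy equivalent to some $\Sp^k$. Here $k\le n-1$, because $\Sigma$ is connected. The Mayer--Vietoris sequence and Alexander duality give
\begin{equation*}
  H_j(\Sigma;\Z)\cong H_j(\Omega;\Z)\oplus H^{n-j}(\Omega;\Z)\qquad\text{for }0<j<n,
\end{equation*}
which proves the claim.
\end{proof}

\section{Extremal examples}\label{sec:examples}
By scaling, an immersion with $\curv(X)\le1$ and $|X|\le L$ shows that $\mathcal C(\Sigma)\le L$. Both families below are tubes of radius one.

\begin{proof}[Proof of \Cref{cor:values}]
\textbf{Connected sums.}
The Betti numbers of the manifolds in (1) add up to $2g+2\ge6$, so \Cref{thm:main} gives the lower bound.

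For the upper bound, let $\rho'>4/\sqrt3$. On the sphere of radius $\rho'$ in $\R^3$, a circle of Euclidean radius $2$ bounds a cap of angular radius $\arcsin(2/\rho')<\pi/3$. We remove three such open caps with disjoint closures and regard the remaining surface $K$ as a subset of $\R^{n+1}$.

Every point at distance less than $2$ from $K$ has a unique nearest point in $K$. Indeed, its projection to $\R^3$ is nonzero. If the direction of this projection points to $K$, the claim is clear. If it points into one of the caps, the nearest points lie on the boundary circle of that cap, and a point at distance less than $2$ from a circle of radius $2$ has only one nearest point on it.

So $K$ has reach at least $2$ in the sense of \textsc{Federer} \cite{Federer}. Consequently, $\{\operatorname{dist}(\cdot,K)=1\}$ is a $C^{1,1}$ hypersurface with principal curvatures in $[-1,1]$, contained in the ball of radius $1+\rho'$. It bounds a regular neighbourhood of a wedge of two circles, so it is the connected sum of two copies of $\Sp^1\times\Sp^{n-1}$. Mollifying the distance function gives a smooth hypersurface of the same type, with an arbitrarily small loss in both bounds. Letting $\rho'\to4/\sqrt3$ settles $g=2$. The connected sum of $g$ copies is a $(g-1)$-fold cover of this manifold, which gives the upper bound for all $g\ge2$.

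\textbf{Veronese tubes.}
Let $m\in\{1,2,4,8\}$. The Veronese embedding of the projective plane of real dimension $2m$ lies in $\R^{3m+2}$. It can be scaled so that it lies on the sphere of radius $4/\sqrt3$ and all its normal curvatures equal $1/2$, see \cite{Sakamoto,PetruninVeronese}. For $n+1\ge3m+2$, let $\Sigma$ be its unit normal bundle in $\R^{n+1}$, and set $X(p,\eta)\coloneqq p+\eta$.

The principal curvatures of $X$ are $1$ and numbers of the form $\mu/(1+\mu)$ with $|\mu|\le1/2$. Hence
\begin{equation*}
  \curv(X)=1,\qquad|X|\le1+\frac4{\sqrt3}.
\end{equation*}
The radial direction is a section of the sphere bundle $\Sigma$. By the Gysin sequence, the $\Z_2$-Betti numbers of $\Sigma$ add up to six. So \Cref{thm:main} shows that the rescaled immersion $X$ is a minimizer.
\end{proof}

\end{document}
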